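\documentclass{article}

\title{Pinned Configuration Sets in the Plane:\\ the Sharp Threshold for Four or More Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\dimH}{dim_H}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\maketitle

\begin{abstract}
Given $E\subseteq\R^2$ and a pin $x$, when do the tuples $(x,y_1,\dots,y_k)$ with $y_j\in E$ determine a set of congruence classes of positive measure? For $k=1$ this is the pinned Falconer distance problem. A dimension count shows that no threshold below $2-\frac1k$ is possible. We prove that, for every $k\geq3$, it suffices that $E$ be analytic with $\dimH E>2-\frac1k$. The conclusion holds for all pins outside a set of dimension at most $1+(k-1)(2-\dimH E)$, and hence for most pins in $E$. The main step is an $L^3$ smoothing estimate on the group of rigid motions. The cases $k=1$ and $k=2$ are not settled here.
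\end{abstract}

\section{Introduction}

For $E\subseteq\R^2$ and $x\in\R^2$, write
\[
\Delta_xE=\{|x-y| : y\in E\}
\]
for the \textit{pinned distance set}. The pinned form of Falconer's conjecture \cite{Fal85} predicts that if $\dimH E>1$, then $\Delta_xE$ has positive length for most $x\in E$. Guth, Iosevich, Ou and Wang \cite{GIOW} obtained pins with this property when $\dimH E>5/4$. Stull \cite{Stull} showed that $\dimH\Delta_xE\geq\frac12+\frac14\dimH E$ whenever $\dimH E>1$ and $x$ avoids a set of dimension at most one. His bound was improved in \cite{FS,IY}. The unpinned conjecture was recently resolved by OpenAI \cite{OpenAI} (see also \cite{BIY}). To our knowledge the pinned conjecture in the plane remains open.

A distance is the congruence class of a pair of points, and the same question can be asked for $k+1$ points. For $y_1\neq x$, let $O$ be the rotation taking $y_1-x$ to the positive horizontal axis, and put
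\[
\Phi_x(y_1,\dots,y_k)=\big(|y_1-x|,\,O(y_2-x),\dots,O(y_k-x)\big)\in\R^{2k-1}.
\]
This vector records $(x,y_1,\dots,y_k)$ up to rigid motion. The \textit{pinned configuration set} is
\[
\Delta^k_xE=\{\Phi_x(y_1,\dots,y_k): y_1,\dots,y_k\in E,\ y_1\neq x\}.
\]
The map $\Phi_x$ is locally Lipschitz. So if the Hausdorff and box dimensions of $E$ are both equal to $s<2-\frac1k$, then $\dimH\Delta_x^kE\leq ks<2k-1$, and $\Delta^k_xE$ is null for every pin. The pinned Falconer problem for $k+1$ points asks whether $2-\frac1k$ is the true threshold. For $k=1$ this is the conjecture above.

Earlier work has mostly concerned the larger, unpinned set $\bigcup_{x\in E}\Delta_x^kE$. Greenleaf, Iosevich, Liu and Palsson \cite{GILP} introduced a group action method for it and obtained the threshold $8/5$ for triangles. For general $k$, Chatzikonstantinou, Iosevich, Mkrtchyan and Pakianathan \cite{CIMP} showed that the unpinned threshold lies between $2-\frac1k$ and $2-\frac1{k+1}$. Inserting Wolff's bound for circular means \cite{Wolff99} into the same method lowers the upper bound to $2-\frac{2}{2k+1}$. For recent work on pinned graphs and on simplices, see \cite{BFOPR,PSX}. We know of no rigid planar configuration for which the sharp pinned threshold has been found.

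We solve the pinned problem for all configurations of at least four points.

\begin{thm}\label{thm:main}
Let $k\geq3$, and let $E\subseteq\R^2$ be an analytic set with $\dimH E>2-\frac1k$. Then $\Delta_x^kE$ has positive $(2k-1)$-dimensional Lebesgue measure for all $x\in\R^2$ outside a set of Hausdorff dimension at most
\[
1+(k-1)(2-\dimH E).
\]
\end{thm}

The hypothesis says exactly that the last quantity is smaller than $\dimH E$. So the conclusion holds for all $x\in E$ outside a subset of strictly smaller dimension. The threshold is sharp by the dimension count above. We make no sharpness claim for the size of the exceptional set, and we do not reach the conjectured pinned thresholds for $k=1$ or $k=2$.

A graph on $\{0,\dots,k\}$ is \textit{independent} if the map sending a placement of its vertices in $\R^2$ to the vector of squared edge lengths is a submersion at some point. Minimally rigid graphs are the independent graphs with $2k-1$ edges.

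\begin{cor}\label{cor:graphs}
Let $k$ and $E$ be as in Theorem \ref{thm:main}, and let $x$ lie outside its exceptional set. For every independent graph on $\{0,\dots,k\}$ with at least one edge, the placements with vertex $0$ at $x$ and all other vertices in $E$ give a set of edge length vectors of positive Lebesgue measure.
\end{cor}

We now sketch the argument, which is analytic rather than algorithmic. Let $\mu$ be an $s$-dimensional measure on $E$. Following Elekes and Sharir \cite{ES} and Guth and Katz \cite{GK}, we view the rigid motions taking $y$ to $y'$ as a line in $\R^3$. Averaging these lines against $\mu\times\mu$ gives a function on the motion group. As in \cite{GILP}, configurations are counted by its moments. In the pinned problem the moment must be taken over the rotations about the pins. These form a set of dimension only $1+s$, so it is not enough that the function lie in some $L^p$ space. Its high frequencies must decay at a definite rate.

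Our main estimate, Theorem \ref{thm:L3}, says that for suitable $\mu$ the part $F_\delta$ of this function at frequency $1/\delta$ satisfies
\begin{equation}\label{eq:intro}
\int|F_\delta|^3\lesssim\delta^{2s-3-\ve},\qquad 3/2<s<2.
\end{equation}
With $N=\delta^{-s}$, the exponent corresponds to the sharp bound $O(N^4)$ for the number of pairs of congruent triangles among $N$ points (see Rudnev \cite{Rudnev}).

There are three steps. In Section \ref{sec:pinned} we use $L^2$ bounds for pinned distances, obtained by the method of Falconer \cite{Fal82} and Peres and Schlag \cite{PS}. They show that \textit{every} line of our family lies in many planes in which the other lines are well distributed. In Section \ref{sec:incidence} we apply the two-ends Furstenberg theorem of Wang and Wu \cite{WW} inside these planes. That theorem builds on \cite{OS,RW,DW}. The distribution condition we use is a form of the rectangular Katz--Tao condition found, for instance, in \cite{DO}.

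The resulting incidence bound applies only to sparse subsets of the lines, and the restriction is necessary in \cite{WW}. The third step, in Section \ref{sec:smoothing}, removes it by exploiting cancellation. We average a test function along longer and longer segments and truncate after each average. The large parts are controlled by orthogonality and rescaling, in the spirit of the high-low method \cite{GSW}. What survives all the truncations is controlled by a sparse subset. Section \ref{sec:final} deduces Theorem \ref{thm:main}.

\section{Preliminaries}

\subsection{Notation and classical facts}
A \textit{dyadic} number is an integer power of two, and dyadic cubes are half-open. We write $\|m\|$ for the mass of a measure and $f_\delta=\delta^{-n}f(\cdot/\delta)$ for a function on $\R^n$. Throughout,
\[
\tfrac32<s<2,\qquad t=2s-2\in(1,2),\qquad \alpha=t-1=2s-3.
\]
Implicit constants may depend on $s$ and on fixed auxiliary parameters such as $T$, $\eta$ and $\ve$. They never depend on the scales, and in Sections \ref{sec:incidence} and \ref{sec:smoothing} they do not depend on the measures.

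We use the following standard facts (see \cite{BP,Mattila}).
\begin{itemize}
\item An analytic set of dimension greater than $\beta$ contains the compact support of a nonzero measure with $\mu(B(x,r))\leq r^\beta$ for all $x,r$ (Frostman's lemma).
\item For a finite measure $\sigma$ on $\R^n$ and $0<\beta<n$, the integral $\int|\widehat\sigma(\xi)|^2|\xi|^{-\beta}d\xi$ is a constant multiple of $\iint|z-z'|^{\beta-n}d\sigma d\sigma$.
\item If $(\sigma\times\sigma)\{|z-z'|\leq\ve\}\lesssim\ve^n$ as $\ve\to0$, then $\sigma$ has an $L^2$ density.
\item Let $W(z)=(1+|z|)^{-N}$ with $N>n$. If $f$ is bounded and $\widehat f$ is supported in a ball of radius $O(1/\delta)$, then $|f|^r\lesssim|f|^r*W_\delta$ for $r\geq1$. We call this \textit{local constancy}.
\end{itemize}

\subsection{Rigid motions and lines}
Let $J$ be the rotation by $\pi/2$. Then $r_\tau=(I-\tau J)^{-1}(I+\tau J)$ is the rotation by $2\arctan\tau$. To a pair $(y,y')\in\R^2\times\R^2$ we attach the line in $\R\times\R^2$ which is the graph of
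\[
\ell(\tau)=\ell_{y,y'}(\tau)=q-\tau Jp,\qquad q=y'-y,\quad p=y+y'.
\]
We identify the pair with its line and call $p$ its \textit{direction}. Since $\ell_{y,y'}(\tau)=(I-\tau J)(y'-r_\tau y)$,
\begin{equation}\label{eq:lines}
|\ell_{z,z'}(\tau)-\ell_{y,y'}(\tau)|=\sqrt{1+\tau^2}\,\big|(z'-y')-r_\tau(z-y)\big|.
\end{equation}

Fix a real, even Schwartz function $\varphi$ on $\R^2$ with $\widehat\varphi=1$ for $|\xi|\leq1$ and $\widehat\varphi=0$ for $|\xi|\geq2$. Let $\psi=\varphi-\varphi_2$, so that $\widehat\psi$ is supported in $\frac12\leq|\xi|\leq2$. For a finite measure $m$ on lines, define
\[
F_{m,\delta}(\tau,b)=\int\psi_\delta(b-\ell(\tau))\,dm(\ell),\qquad(\tau,b)\in\R\times\R^2.
\]
For every $\tau$ we have $\|F_{m,\delta}(\tau,\cdot)\|_1\lesssim\|m\|$ and $\|F_{m,\delta}(\tau,\cdot)\|_\infty\lesssim\delta^{-2}\|m\|$.

\subsection{Two lemmas on sparse sets}
Let $\delta$ be dyadic and $\beta>0$. A finite set in $\R^n$ is \textit{$(\delta,\beta)$-sparse} if every dyadic cube of side $r\geq\delta$ contains at most $(r/\delta)^\beta$ of its points. The following discrete Frostman lemma is standard, and a proof is in the appendix.

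\begin{lem}\label{lem:greedy}
Every bounded set $A\subseteq\R^n$ has a $(\delta,\beta)$-sparse subset $A'$ and a cover by dyadic cubes of sides $r_i\geq\delta$, each meeting $A$, such that
\[
\sum_i(r_i/\delta)^\beta\leq2\,\#A'.
\]
\end{lem}

Since $\#A'\lesssim\delta^{-\beta}$, the sides $r_i$ are bounded in terms of $\beta$, $n$ and the diameter of $A$, when $\delta\leq1$.

The only deep result we use is the following. A family of planar lines is a \textit{Katz--Tao $(\delta,t)$-set} if every ball of radius $r\geq\delta$ in the space of lines contains $O((r/\delta)^t)$ of them.

\begin{thm}[{Wang and Wu \cite[Theorem 1.5]{WW}}]\label{thm:WW}
Let $0<\ve_2<\ve_1<1$, and let $\cL$ be a $\delta$-separated Katz--Tao $(\delta,t)$-set of lines. For $l\in\cL$, let $Z(l)$ be a union of $\delta$-balls in the unit disc, contained in the $\delta$-neighborhood of $l$, with $|Z(l)|\geq\lambda\delta$. Assume that $|Z(l)\cap U|\lesssim\delta^{\ve_2}|Z(l)|$ for every $\delta\times\delta^{\ve_1}$ tube $U$ along $l$. Put
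\[
\Gamma=\sup_{l\in\cL,\ z\in l,\ \delta\leq r\leq1}(\delta/r)^{2-t}\,\delta^{-2}|Z(l)\cap B(z,r)|.
\]
Then, for every $\ve>0$,
\[
\Big|\bigcup_{l}Z(l)\Big|\gtrsim\delta^{\ve+t\ve_1/2}\,\delta^{(t-1)/2}\lambda^{1/2}\,\Gamma^{-1/2}\sum_l|Z(l)|.
\]
\end{thm}

We need it in the following counting form.

\begin{lem}\label{lem:WW}
Let $0<\eta<1$, and let $\delta\leq1$ be dyadic. Let $\cL$ be a family of lines $l(\tau)=c_0+c_1\tau$ whose parameters form a $(\delta,t)$-sparse subset of $[-2,2]^2$. Suppose that each $l\in\cL$ comes with a $(\delta,2-t)$-sparse set $Y(l)\subseteq[0,1)$ such that $\#Y(l)\geq n$ and
\[
\#(Y(l)\cap I)\leq|I|^\eta\,\#Y(l)
\]
for all dyadic intervals $I$ with $|I|\geq\delta$. Then the points $(\tau,l(\tau))$, for $l\in\cL$ and $\tau\in Y(l)$, meet $\gtrsim\delta^{2\eta}\delta^{t/2}n^{3/2}\#\cL$ dyadic $\delta$-squares.
\end{lem}
\begin{proof}
Pass to a $\delta$-separated subfamily of comparable size, and shrink the picture by a constant factor so that it lies in the unit disc. Let $Z(l)$ be the union of the $\delta$-balls around the given points of $l$. Then $\lambda\sim n\delta$ is permitted, and $\Gamma\lesssim1$. Apply Theorem \ref{thm:WW} with $\ve=\ve_1=\eta$ and $\ve_2=\eta^2$, and divide by $\delta^2$.
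\end{proof}

\section{Pinned distance estimates}\label{sec:pinned}

Two lines $\ell_{y,y'}$ and $\ell_{z,z'}$ are coplanar exactly when $|z-y|=|z'-y'|$. So the lines coplanar with $\ell_{y,y'}$ are governed by the pinned distances from $y$ and from $y'$. We cannot discard individual lines, since all pairs $(y,y')$ enter the count of configurations. We can, however, discard bad pins. This section shows that doing so makes every remaining line good.

For a measure $\mu$, let $D_y(w,u,\delta)$ be the $\mu\times\mu$ measure of the set of pairs $(z_1,z_2)$ such that
\[
|z_1-y|\leq w,\qquad|z_1-z_2|\leq u,\qquad\big||z_1-y|^2-|z_2-y|^2\big|\leq w\delta.
\]
Call a measure $\mu$ on the closed unit disc \textbf{\textit{admissible}} if
\begin{itemize}
\item[(A1)] $\mu(B(x,r))\leq r^s$ for all $x$ and $r$, and
\item[(A2)] $D_y(w,u,\delta)\leq\delta\,w^su^{s-1}$ for all $y\in\spt\mu$, $\delta>0$ and $0<u\leq w$.
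\end{itemize}
Both conditions are scale invariant. That is, if we restrict an admissible measure to $B(y_0,r)$, push it forward under $z\mapsto(z-y_0)/r$ and multiply by $r^{-s}$, the result is admissible. Let $\cM$ be the class of measures $m$ on lines such that $m\leq\mu\times\mu'$ for some admissible $\mu$ and $\mu'$. Every $m\in\cM$ has $\|m\|\leq1$, and its lines have $|p|,|q|\leq2$.

\begin{thm}\label{thm:admissible}
Let $s<s_0<2$, and let $\mu$ be a nonzero measure on the closed unit disc with $\mu(B(x,r))\leq r^{s_0}$ for all $x,r$. There are a compact set $K$ with $\mu(K)>0$ and a constant $c>0$ such that $c\mu|_K$ is admissible.
\end{thm}
\begin{proof}
Let $u\leq w\leq2$ be dyadic. For a dyadic square $Q$ of side $u$, let $\sigma_{y,Q}$ be the image of $\mu|_{3Q}$ under $z\mapsto|z-y|^2$. Put
\[
\mathcal E_y(w,u)=\sum_{Q:\ \dist(Q,y)\leq w}\|\sigma_{y,Q}\|_2^2,
\]
where the norm is infinite if there is no $L^2$ density. Every pair counted by $D_y(w,u,\delta)$ lies in $3Q\times3Q$ for one of these squares. Hence
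\begin{equation}\label{eq:DE}
D_y(w,u,\delta)\leq2w\delta\,\mathcal E_y(w,u).
\end{equation}

Fix $Q$, with center $z_Q$, and write $z=z_Q+u\hat z$ and $y=z_Q+w\hat y$. Then
\[
|z-y|^2=w^2|\hat y|^2+uw\Big(-2\hat y\cdot\hat z+\frac uw|\hat z|^2\Big).
\]
Let $\sigma$ be the image of $\mu|_{3Q}$ under $z\mapsto(\hat z,\frac uw|\hat z|^2)\in\R^3$. It is supported in a fixed ball and gives mass $\lesssim(ur)^{s_0}$ to balls of radius $r$. By Plancherel's theorem,
\[
\|\sigma_{y,Q}\|_2^2=\frac1{uw}\int_\R|\widehat\sigma(-2r\hat y,r)|^2\,dr.
\]
Consider the image of $dr\,d\mu(y)$, restricted to $\dist(Q,y)\leq w$, under $(r,y)\mapsto(-2r\hat y,r)$. As $|\hat y|\lesssim1$, it gives mass $\lesssim w^{s_0}(1+|\xi|)^{-s_0}$ to the unit ball around $\xi$. Local constancy of $\widehat\sigma$ therefore gives
\[
\int_{\dist(Q,y)\leq w}\|\sigma_{y,Q}\|_2^2\,d\mu(y)\lesssim\frac{w^{s_0}}{uw}\int_{\R^3}|\widehat\sigma(\xi)|^2|\xi|^{-s_0}d\xi\lesssim(uw)^{s_0-1}\mu(3Q).
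\]
The last step uses the energy formula and $3-s_0<s_0$. Summing over $Q$, we get $\int\mathcal E_y(w,u)\,d\mu(y)\lesssim(uw)^{s_0-1}$.

It follows that $\sum_{u\leq w\leq2}(uw)^{1-s}\mathcal E_y(w,u)$ is $\mu$-integrable, and so is bounded on a compact set $K$ of positive measure. By \eqref{eq:DE}, the bound in (A2) holds up to a constant for $y\in K$ and dyadic $u\leq w\leq2$. Rounding up extends this to all $u\leq w\leq2$. For $w>2$, use $D_y(w,u,\delta)\leq D_y(2,\min\{u,2\},w\delta/2)$. A small enough $c$ now gives (A1) and (A2).
\end{proof}

For each unit vector $v$, the line $\ell$ lies in the plane
\begin{equation}\label{eq:plane}
\{(\tau,b): b\cdot v=q\cdot v-\tau\,Jp\cdot v\}.
\end{equation}
The next lemma bounds the mass of the lines which lie near this plane and stay close to $\ell$ for a time $\rho$.

\begin{lem}\label{lem:coplanar}
Let $\mu,\mu'$ be admissible, and let $\ell=\ell_{y,y'}$ with $y\in\spt\mu$ and $y'\in\spt\mu'$. Let $|\tau_0|\leq C_0$, $0<\delta\leq\rho\leq1$ and $w\geq\delta/\rho$. For $v\in S^1$, let $N_v(\ell,w)$ be the $\mu\times\mu'$ measure of the set of lines $\tilde\ell$, with parameters $(\tilde q,\tilde p)$, such that
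\begin{gather*}
|(\tilde q-q)\cdot v|\leq\delta,\qquad|J(\tilde p-p)\cdot v|\leq\delta,\\
|\tilde p-p|\leq C_0w,\qquad|\tilde\ell(\tau_0)-\ell(\tau_0)|\leq C_0\rho w.
\end{gather*}
Then $\int_{S^1}N_v(\ell,w)\,dv\lesssim\delta^2\rho^{t/2}w^t$, with a constant depending only on $C_0$ and $s$.
\end{lem}
\begin{proof}
Write $\tilde\ell=\ell_{y+a,y'+a'}$, so that $\tilde q-q=a'-a$ and $\tilde p-p=a'+a$. The first two conditions imply that $a'$ is within $2\delta$ of the reflection of $a$ across $\R v$. This forces $||a|-|a'||\leq2\delta$, and it holds for a set of $v$ of measure $\lesssim\delta/|a|$. The last two conditions, with \eqref{eq:lines}, give $|a|\lesssim w$ and $|a'-r_{\tau_0}a|\lesssim\rho w$.

By (A1), the lines with $|a|<8\delta$ contribute $\lesssim\delta^{2s}=\delta^2\delta^t\leq\delta^2\rho^{t/2}w^t$.

Now consider $w_1\leq|a|<2w_1$, where $8\delta\leq w_1\lesssim w$, and put $u=\min\{w_1,\rho w\}\geq\delta$. Divide the annulus $w_1/2\leq|a|\leq4w_1$ into polar cells of radial length about $\delta$ and angular width about $u/w_1$. If $a$ lies in a cell $\mathsf c$, then $r_{\tau_0}^{-1}a'$ lies in one of $O(1)$ cells near $\mathsf c$. By Cauchy--Schwarz, the measure of the relevant pairs $(a,a')$ is
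\[
\lesssim\Big(\sum_{\mathsf c}\mu(y+\mathsf c)^2\Big)^{1/2}\Big(\sum_{\mathsf c}\mu'(y'+r_{\tau_0}\mathsf c)^2\Big)^{1/2}\lesssim\delta\,w_1^su^{s-1}.
\]
Here we used (A2) at $y$ and at $y'$: two points of a common cell are counted by $D_y(Cw_1,Cu,C\delta)$. Multiplying by $\delta/w_1$ and summing over $w_1=2^j\delta$ gives
\[
\sum_{w_1\lesssim w}\delta^2w_1^{s-1}(\rho w)^{s-1}\lesssim\delta^2\rho^{t/2}w^t.\qedhere
\]
\end{proof}

\section{Incidence results}\label{sec:incidence}

Fix an integer $T\geq1$ and a dyadic $\delta\leq\frac12$. Let $\Omega\subseteq\R^3$ be a finite union of dyadic $\delta$-cubes. For a line $\ell$, let $n_\Omega(\ell)$ be the largest size of a $(\delta,2-t)$-sparse subset of
\[
\{\tau\in[-T,T]:(\tau,\ell(\tau))\in\Omega\}.
\]

\begin{thm}\label{thm:incidence}
For every $\ve>0$ and $m\in\cM$,
\[
\int\delta\,n_\Omega(\ell)\,dm(\ell)\lesssim\delta^{-\ve}\big(\delta^\alpha\|m\|\big)^{1/3}|\Omega|^{2/3}.
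\]
\end{thm}

We sort the lines into the planes \eqref{eq:plane} for one well chosen $v$ and apply Lemma \ref{lem:WW} in each plane. That lemma has a two-ends hypothesis, so we first pass to an interval of some length $\rho$ on each line, as in Wolff's two-ends reduction \cite{Wolff95}. The factor $\rho^{t/2}$ in Lemma \ref{lem:coplanar} pays exactly for this localization.

\begin{proof}
Let $m\leq\mu\times\mu'$, let $\eta>0$ be small, and write $\Lambda=\log(1/\delta)$.

\medskip
\noindent\textit{Reduction to two ends.} For each line with $n_\Omega(\ell)\geq1$, take a sparse set of size $n_\Omega(\ell)$ as in the definition. Among the dyadic intervals $I$ with $\delta\leq|I|\leq1$, choose $I(\ell)$ to maximize $|I|^{-\eta}$ times the number of points of this set in $I$. Let $Y(\ell)$ be the part of the set in $I(\ell)$. Then $\#Y(\ell)\gtrsim\delta^\eta n_\Omega(\ell)$, and
\begin{equation}\label{eq:twoends}
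\#(Y(\ell)\cap I')\leq(|I'|/|I(\ell)|)^\eta\,\#Y(\ell)
\end{equation}
for dyadic $I'\subseteq I(\ell)$ with $|I'|\geq\delta$. The choice of $I(\ell)$ can be made to depend only on which $\delta$-intervals contain a time at which $\ell$ is in $\Omega$, so it is measurable.

Splitting $m$ into $O(\Lambda^2)$ pieces, we may assume that $|I(\ell)|=\rho$ and $n\leq n_\Omega(\ell)<2n$ for all lines. It then suffices to prove
\begin{equation}\label{eq:weak}
\|m\|\,n^{3/2}\delta^{2-t/2}\lesssim\delta^{-5\eta}|\Omega|.
\end{equation}
Indeed, the left side equals $\|m\|(n\delta)^{3/2}\delta^{-\alpha/2}$, and $\eta$ is arbitrary.

\medskip
\noindent\textit{Choice of planes.} Put $\delta_1=\delta/\rho$. Define $N_v(\ell,w)$ as in Lemma \ref{lem:coplanar}, with $C_0=T+3$ and with $\tau_0$ the left endpoint of $I(\ell)$. By that lemma and Markov's inequality, for each $\ell$ at least half of the vectors $v$ satisfy
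\begin{equation}\label{eq:good}
N_v(\ell,w)\lesssim\Lambda\,\delta^2\rho^{t/2}w^t\qquad\text{for all dyadic }w\text{ with }\delta_1\leq w\lesssim1.
\end{equation}
By Fubini's theorem, there is a $v$ such that \eqref{eq:good} holds for at least half of the mass of $m$. Fix it and discard the other lines.

Sort the remaining lines into groups according to three data:
\begin{itemize}
\item the dyadic $\delta$-square $P$ containing $(q\cdot v,\,Jp\cdot v)$,
\item the interval $I=I(\ell)$, with left endpoint $\tau_0$, and
\item the dyadic interval $[b_0,b_0+\rho)$ containing $\ell(\tau_0)\cdot Jv$.
\end{itemize}
For $|\tau|\leq T$, the lines with a given $P$ stay within $O(\delta)$ of one plane $\Pi_P$ of the form \eqref{eq:plane}. We use $(\tau,b\cdot Jv)$ as coordinates on it.

\medskip
\noindent\textit{The bound for one group.} Consider a group of mass $M$. After translating by $(\tau_0,b_0)$ and dilating by $1/\rho$, the planar line $\tau\mapsto\ell(\tau)\cdot Jv$ has parameters
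\[
c_0=(\ell(\tau_0)\cdot Jv-b_0)/\rho\in[0,1),\qquad c_1=-p\cdot v\in[-2,2].
\]
Suppose that two lines $\ell,\tilde\ell$ of the group have parameters in a common dyadic square of side $w\geq\delta_1$. They share $P$, and $\delta\leq\rho w$, so $\tilde\ell$ is counted by $N_v(\ell,w)$.

Apply Lemma \ref{lem:greedy}, with scale $\delta_1$ and exponent $t$, to the set of parameters, and use \eqref{eq:good} on each square of the cover. We obtain a subfamily $\cL$ of the group, with $(\delta_1,t)$-sparse parameters, such that
\[
M\lesssim\Lambda\,\delta^2\rho^{t/2}\delta_1^t\,\#\cL.
\]
The rescaled sets $Y(\ell)$ are $(\delta_1,2-t)$-sparse and satisfy \eqref{eq:twoends}. So Lemma \ref{lem:WW} applies at scale $\delta_1$. Undoing the rescaling, the number of dyadic $\delta$-squares met by the points $(\tau,\ell(\tau)\cdot Jv)$, for $\ell\in\cL$ and $\tau\in Y(\ell)$, is
\begin{equation}\label{eq:group}
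\gtrsim\delta^{2\eta}\delta_1^{t/2}(\delta^\eta n)^{3/2}\,\#\cL\gtrsim\delta^{5\eta}n^{3/2}\delta^{-2-t/2}M.
\end{equation}
Here we used $\rho\delta_1=\delta$.

\medskip
\noindent\textit{Summation.} For fixed $P$, each $\delta$-square is counted in \eqref{eq:group} by $O(1)$ groups. Each counted square meets the projection of a cube of $\Omega$ which lies within $O(\delta)$ of $\Pi_P$. A given cube lies within $O(\delta)$ of only $O(\delta^{-1})$ of the planes $\Pi_P$, since the squares $P$ range over a bounded set. Summing \eqref{eq:group} over all groups therefore gives
\[
\delta^{5\eta}n^{3/2}\delta^{-2-t/2}\|m\|\lesssim\delta^{-1}\cdot\delta^{-3}|\Omega|,
\]
which is \eqref{eq:weak}.
\end{proof}

\section{Smoothing on the motion group}\label{sec:smoothing}

We now prove the precise form of \eqref{eq:intro}. The linear dependence on $\|m\|$ is used twice: in the induction, and later to handle rotations by small angles.

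\begin{thm}\label{thm:L3}
For every $T\geq1$, $\ve>0$, dyadic $\delta\leq1$ and $m\in\cM$,
\[
\int_{|\tau|\leq T}\int_{\R^2}|F_{m,\delta}|^3\,db\,d\tau\lesssim\delta^{\alpha-\ve}\|m\|.
\]
\end{thm}

For $\gamma>0$, let $H(\gamma)$ be the assertion that this inequality holds with $\ve=\gamma$, for every $T$. The trivial $L^1$ and $L^\infty$ bounds give $H(5)$. We will show that $\gamma$ can always be lowered.

Here is the idea. We pair $F_{m,\delta}$ with a test function. Lines whose directions agree to within $w$ are indistinguishable on segments of length $\delta/w$. So, against those lines, the test function can be replaced by its average along such segments. Where this average is much larger than $w^\alpha$, orthogonality and a rescaled form of $H(\gamma)$ give a gain. We remove those parts, one scale after another. A function whose averages have been capped at about $w^\alpha$ at every scale behaves along each line like the indicator of a $(\delta,2-t)$-sparse set. Theorem \ref{thm:incidence} applies to it.

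In this section $0<\eta<1/10$ is fixed and $T$ is an integer. We may assume that $\delta$ is small in terms of $\eta$.

\subsection{Rescaling and orthogonality}
For a dyadic square $\omega\subseteq\R^2$, let $m_\omega$ be the restriction of $m$ to the lines with direction $p\in\omega$, and let $F_\omega=F_{m_\omega,\delta}$.

\begin{lem}\label{lem:rescale}
Assume $H(\gamma)$. If $\omega$ has side $w$ with $\delta^{1-\eta}\leq w\leq1$, then
\[
\int_{|\tau|\leq T}\int|F_\omega|^3\lesssim\delta^{\alpha-\gamma}w^{\alpha+2}\|m_\omega\|.
\]
\end{lem}
\begin{proof}
Split $m_\omega$ into pieces $m_i$ according to the dyadic $w$-square containing $q$. Let $\ell_i=\ell_{y_i,y_i'}$ be the line whose parameters $(q,p)$ are the centers of the two squares. Each line of $m_i$ has $|y-y_i|<w$ and $|y'-y_i'|<w$. Let $\tilde m_i$ be $w^{-2s}$ times the image of $m_i$ under
\[
(y,y')\mapsto\big((y-y_i)/w,\ (y'-y_i')/w\big).
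\]
By scale invariance $\tilde m_i\in\cM$. Since $\ell_{y,y'}$ is linear in $(y,y')$,
\[
F_{m_i,\delta}(\tau,b)=w^{2s-2}F_{\tilde m_i,\delta/w}\Big(\tau,\frac{b-\ell_i(\tau)}w\Big).
\]
Thus $H(\gamma)$ gives
\[
\int_{|\tau|\leq T}\int|F_{m_i,\delta}|^3\lesssim w^{6s-4}(\delta/w)^{\alpha-\gamma}w^{-2s}\|m_i\|\leq\delta^{\alpha-\gamma}w^{\alpha+2}\|m_i\|.
\]
The parallel tubes $\{|\tau|\leq T,\ |b-\ell_i(\tau)|\leq(T+2)w\}$ have bounded overlap. Because $w\geq\delta^{1-\eta}$, the $L^3$ norm of $F_{m_i,\delta}$ on the part of $\{|\tau|\leq T\}$ outside its tube is $O(\delta^{100}\|m_i\|)$. Summing over $i$ proves the lemma.
\end{proof}

Fix real, even Schwartz functions $\chi$ on $\R$ and $\zeta$ on $\R^2$ as follows. The function $\widehat\chi$ equals $1$ on $[-2,2]$ and vanishes outside $[-4,4]$. The function $\widehat\zeta$ equals $1$ on $\frac12\leq|\xi|\leq2$ and vanishes outside $\frac14\leq|\xi|\leq4$. If $\omega$ has side $w$ and center $p_\omega$, put $\rho=\delta/w$ and
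\[
K_\omega(\tau,b)=\chi_\rho(\tau)\,\zeta_\delta(b+\tau Jp_\omega).
\]
This kernel is even, $\|K_\omega\|_1\lesssim1$, and
\[
\widehat{K_\omega}(\xi_0,\xi)=\widehat\zeta(\delta\xi)\,\widehat\chi\big(\rho(\xi_0-\xi\cdot Jp_\omega)\big).
\]

\begin{lem}\label{lem:kernel}
We have $K_\omega*F_\omega=F_\omega$. Moreover, if $\omega$ runs over the dyadic squares of side $w$ inside a square of side $Sw$, where $S\geq1$, then
\[
\sum_\omega\|K_\omega*G\|_2^2\lesssim S\|G\|_2^2\qquad\text{for all }G\in L^2(\R^3).
\]
\end{lem}
\begin{proof}
The function $\psi_\delta(b-q+\tau Jp)$ has Fourier support where $\xi_0=\xi\cdot Jp$ and $\frac12\leq\delta|\xi|\leq2$. If $p\in\omega$, then $\rho|\xi\cdot J(p-p_\omega)|\leq2$ there, so $\widehat{K_\omega}=1$ on that support. This proves the first claim.

If $\widehat{K_\omega}(\xi_0,\xi)\neq0$, then $|\xi|\geq1/(4\delta)$ and $|\xi_0-\xi\cdot Jp_\omega|\leq4/\rho$. For fixed $(\xi_0,\xi)$ this confines $p_\omega$ to a strip of width $O(w)$, which contains $O(S)$ of the centers. The second claim follows from Plancherel's theorem.
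\end{proof}

\subsection{Averaging and truncation}

\begin{lem}\label{lem:step}
Assume $H(\gamma)$. For every $m\in\cM$ and every finite union $\Omega\subseteq[-T,T]\times\R^2$ of dyadic $\delta$-cubes,
\[
\int_\Omega|F_{m,\delta}|\lesssim\big(\delta^{(\eta-\gamma)/3}+\delta^{-6\eta}\big)\big(\delta^\alpha\|m\|\big)^{1/3}|\Omega|^{2/3}.
\]
\end{lem}
\begin{proof}
We may assume that $\Omega$ is nonempty. Then $|\Omega|\geq\delta^3$, so errors of size $O(\delta^{100}\|m\|)$ are acceptable.

Let $S$ be dyadic with $\delta^{-\eta}\leq S<2\delta^{-\eta}$. Put
\[
w_j=S^{-j},\qquad\rho_j=\delta/w_j,\qquad\theta_j=\delta^{-\eta}w_j^\alpha,\qquad L=\delta^{-\eta/2}.
\]
Let $j_*\leq1/\eta$ be the largest $j$ with $\rho_j\leq\delta^\eta$. Let $\mathcal D_j$ be the set of dyadic squares of side $w_j$ in $[-4,4)^2$. For $\omega\in\mathcal D_j$, let $K'_\omega$ be the restriction of $K_\omega$ to
\[
|\tau|\leq L\rho_j,\qquad|b+\tau Jp_\omega|\leq L\delta.
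\]
By rapid decay, $\|K_\omega-K'_\omega\|_1\lesssim\delta^{100}$.

\medskip
\noindent\textit{The decomposition.} Let $h=\one_\Omega\operatorname{sgn}F_{m,\delta}$, and set $G_\omega=h$ for $\omega\in\mathcal D_0$. Given $G_\omega$ with $\omega\in\mathcal D_j$, split it into its large and small parts,
\[
G_\omega^+=G_\omega\one_{\{|G_\omega|>\theta_j\}},\qquad G_\omega^-=G_\omega\one_{\{|G_\omega|\leq\theta_j\}}.
\]
If $j<j_*$, define $G_{\omega'}=K'_{\omega'}*G^-_\omega$ for each $\omega'\in\mathcal D_{j+1}$ contained in $\omega$. There are boundedly many levels. So all these functions are $O(1)$ and are supported in $|\tau|\leq T+1$. By Lemma \ref{lem:kernel} and induction on $j$,
\begin{equation}\label{eq:L2}
\sum_{\omega\in\mathcal D_j}\|G_\omega\|_2^2\lesssim w_j^{-1}|\Omega|.
\end{equation}
We have $F_\omega=\sum_{\omega'\subseteq\omega}F_{\omega'}$. By Lemma \ref{lem:kernel} again,
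\[
\langle F_{\omega'},G_\omega^-\rangle=\langle F_{\omega'},G_{\omega'}\rangle+O(\delta^{100}\|m_{\omega'}\|).
\]
Iterating these two identities gives
\begin{equation}\label{eq:decomp}
\int_\Omega|F_{m,\delta}|=\sum_{j=0}^{j_*}\sum_{\omega\in\mathcal D_j}\langle F_\omega,G^+_\omega\rangle+\sum_{\omega\in\mathcal D_{j_*}}\langle F_\omega,G^-_\omega\rangle+O(\delta^{100}\|m\|).
\end{equation}

\medskip
\noindent\textit{The large parts.} On level $j$ we have $|G^+_\omega|^{3/2}\leq\theta_j^{-1/2}|G_\omega|^2$. H\"older's inequality, Lemma \ref{lem:rescale} (with $T+1$) and \eqref{eq:L2} give
\begin{align*}
\sum_{\omega\in\mathcal D_j}|\langle F_\omega,G_\omega^+\rangle|
&\lesssim\big(\delta^{\alpha-\gamma}w_j^{\alpha+2}\|m\|\big)^{1/3}\big(\theta_j^{-1/2}w_j^{-1}|\Omega|\big)^{2/3}\\
&=\delta^{(\eta-\gamma)/3}\big(\delta^\alpha\|m\|\big)^{1/3}|\Omega|^{2/3}.
\end{align*}

\medskip
\noindent\textit{The small part along one line.} Fix a line $\ell$, and let $\omega_j\in\mathcal D_j$ contain its direction $p$. Put $R_j=(1+2(j_*-j))L\delta$ and
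\[
g^\ell_j(\tau)=\sup\{|G^-_{\omega_j}(\tau,b)|:|b-\ell(\tau)|\leq R_j\}.
\]
Since $R_{j_*}=L\delta$ and $\psi$ decays rapidly,
\begin{equation}\label{eq:small}
\sum_{\omega\in\mathcal D_{j_*}}|\langle F_\omega,G^-_\omega\rangle|\lesssim\iint g^\ell_{j_*}(\tau)\,d\tau\,dm(\ell)+\delta^{100}\|m\|.
\end{equation}

Let $|b-\ell(\tau)|\leq R_j$, and let $(\tau',b')$ be in the support of $K'_{\omega_j}$. Since $\ell(\tau-\tau')=\ell(\tau)+\tau'Jp$,
\[
|b-b'-\ell(\tau-\tau')|\leq R_j+|b'+\tau'Jp_{\omega_j}|+|\tau'|\,|p-p_{\omega_j}|\leq R_j+2L\delta=R_{j-1}.
\]
Therefore, for $j\geq1$,
\[
g_j^\ell\leq\Psi_j(g^\ell_{j-1}),\qquad\text{where}\quad\Psi_j(f)=\min\{\theta_j,\ \kappa_j*f\}
\]
and $\kappa_j=\|\zeta\|_1|\chi_{\rho_j}|\one_{[-L\rho_j,L\rho_j]}$. Also $g_0^\ell\leq\one_A$, where $A\subseteq[-T,T]$ is the set of $\tau$ such that $(\tau,b)\in\Omega$ for some $b$ with $|b-\ell(\tau)|\leq R_0$.

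Each $\Psi_j$ is monotone and subadditive on nonnegative functions. Hence so is $\Psi=\Psi_{j_*}\circ\dots\circ\Psi_1$. Let $I$ be an interval of length $\rho_j$, with $0\leq j\leq j_*$. After the first $j$ maps have been applied to $\one_I$, the result is at most $\theta_j$ and is supported in an interval of length $O(L\rho_j)$. Each later map multiplies the integral by $O(1)$. So
\[
\int\Psi(\one_I)\lesssim L\theta_j\rho_j=L\delta^{-\eta}\,\delta\,(\rho_j/\delta)^{2-t}.
\]
A dyadic interval $I$ with $\delta\leq|I|\lesssim1$ is a union of $O(\delta^{-2\eta})$ intervals of length $\rho_j$, where $j\leq j_*$ is largest with $\rho_j\leq|I|$. By subadditivity,
\begin{equation}\label{eq:interval}
\int\Psi(\one_I)\lesssim\delta^{-4\eta}\,\delta\,(|I|/\delta)^{2-t}.
\end{equation}

Let $\Omega'$ be the union of the dyadic $\delta$-cubes within distance $R_0$ of $\Omega$. Then $|\Omega'|\lesssim L^3|\Omega|$, and $(\tau,\ell(\tau))\in\Omega'$ for all $\tau\in A$. By Lemma \ref{lem:greedy}, $A$ is covered by dyadic intervals $I_i$ with $\delta\leq|I_i|\lesssim1$ and $\sum_i(|I_i|/\delta)^{2-t}\leq2n_{\Omega'}(\ell)$. Using \eqref{eq:interval},
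\[
\int g^\ell_{j_*}\leq\sum_i\int\Psi(\one_{I_i})\lesssim\delta^{-4\eta}\,\delta\,n_{\Omega'}(\ell).
\]

\medskip
\noindent\textit{Conclusion.} Integrate the last bound in $\ell$ and apply Theorem \ref{thm:incidence} to $\Omega'$ with $\ve=\eta$. As $|\Omega'|^{2/3}\lesssim\delta^{-\eta}|\Omega|^{2/3}$, the right side of \eqref{eq:small} is
\[
\lesssim\delta^{-6\eta}\big(\delta^\alpha\|m\|\big)^{1/3}|\Omega|^{2/3}.
\]
Together with \eqref{eq:decomp} and the bound for the large parts, this proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:L3}}
Assume $H(\gamma)$, and put $\gamma_1=\max\{\gamma-\eta,\,18\eta\}$. Let $\bar F$ be the function which equals the average of $|F_{m,\delta}|$ on each dyadic $\delta$-cube in $[-T-1,T+1]\times\R^2$, and vanishes elsewhere. For $\kappa>0$, apply Lemma \ref{lem:step}, with $T+1$, to $\Omega=\{\bar F\geq\kappa\}$. This gives
\[
\kappa^3\,|\{\bar F\geq\kappa\}|\lesssim\delta^{\alpha-\gamma_1}\|m\|.
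\]
We have $\bar F\lesssim\delta^{-2}$ and $\int\bar F\lesssim\|m\|$. So the set where $\bar F<\delta$ contributes $O(\delta^2\|m\|)$ to $\int\bar F^3$, and only $O(\log(1/\delta))$ dyadic values of $\kappa$ remain. Hence
\[
\int\bar F^3\lesssim\log(1/\delta)\,\delta^{\alpha-\gamma_1}\|m\|.
\]

The Fourier support of $F_{m,\delta}$ in $\R^3$ lies in a ball of radius $O(1/\delta)$. By local constancy with a large exponent $N$, the $L^3$ norm of $F_{m,\delta}$ on $\{|\tau|\leq T\}$ is $\lesssim\|\bar F\|_3+\delta^{100}\|m\|$. The second term accounts for the region $|\tau|>T+1$.

We have shown that $H(\gamma)$ implies $H(\max\{\gamma-\eta,18\eta\}+\eta/2)$. Starting from $H(5)$, finitely many steps give $H(19\eta)$. Since $\eta$ is arbitrary, the theorem follows.\qed

\section{Measure bounds for pinned configuration sets}\label{sec:final}

By \eqref{eq:lines}, the rotations about a pin $x$ correspond to the line $\ell_{x,x}(\tau)=-2\tau Jx$. For an admissible measure $\mu$, define the Borel function
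\[
V(x,\tau)=\sup_{\ve\leq1\text{ dyadic}}\ve^{-2}(\mu\times\mu)\{\ell:|\ell(\tau)-\ell_{x,x}(\tau)|\leq\ve\}.
\]
It measures how often the rotation about $x$ with parameter $\tau$ takes a point of $\mu$ to another point of $\mu$. Theorem \ref{thm:main} follows from two lemmas. The first bounds $V$ for most pins, and the second turns that bound into positive measure.

\begin{lem}\label{lem:restrict}
Let $k\geq3$ and $1+(k-1)(2-s)<s'<s$. Let $\lambda$ be a compactly supported measure with $\lambda(B(x,r))\leq r^{s'}$ for all $x,r$. Then
\[
\int\int_{-1}^1V(x,\tau)^k\,d\tau\,d\lambda(x)<\infty.
\]
\end{lem}
\begin{proof}
The hypothesis implies $k(2-s)<1$. Choose $\eta>0$ such that
\begin{equation}\label{eq:margins}
1-k(2-s)>2\eta\qquad\text{and}\qquad s'-1-(k-1)(2-s)>2\eta.
\end{equation}
Let $m=\mu\times\mu$ and $W(b)=(1+|b|)^{-N}$ with $N=3/\eta$. All convolutions in this proof are in the variable $b$. For dyadic $\delta\leq1$, put
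\[
M_\delta(x,\tau)=\big(|F_{m,\delta}|*W_\delta\big)(\tau,-2\tau Jx).
\]

We first check that
\begin{equation}\label{eq:VM}
V\lesssim1+\sum_{\delta\leq1}M_\delta.
\end{equation}
Choose a Schwartz function $\Theta\geq0$ with $\Theta\geq1$ on the unit disc and $\widehat\Theta$ supported in the unit disc. The term with parameter $\ve$ in the definition of $V$ is at most $\int\Theta_\ve(b-\ell(\tau))\,dm(\ell)$, evaluated at $b=-2\tau Jx$. Now
\[
\Theta_\ve=\Theta_\ve*\varphi_\ve=\Theta_\ve*\varphi_2+\sum_{\ve\leq\delta\leq1}(\Theta_\ve*\zeta_\delta)*\psi_\delta.
\]
The first term is $O(1)$, and $|\Theta_\ve*\zeta_\delta|\lesssim W_\delta$ for $\ve\leq\delta$. This gives \eqref{eq:VM}. So it suffices to show that $\iint M_\delta^k\lesssim\delta^\eta$.

We have $|\psi_\delta|*W_\delta\lesssim W_\delta$. Integrating first in $y'$ and using (A1), we get
\begin{equation}\label{eq:sup}
M_\delta\lesssim\delta^{s-2}.
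\end{equation}
Hence the range $|\tau|\leq\delta^{1-\eta}$ contributes $\lesssim\delta^{1-\eta-k(2-s)}\leq\delta^\eta$, by \eqref{eq:margins}.

Now let $\rho/2<|\tau|\leq\rho$, where $\rho$ is dyadic and $\delta^{1-\eta}\leq\rho\leq1$. Suppose that $\spt\lambda\subseteq B(0,X)$, and let $m_\rho$ be the restriction of $m$ to the pairs with $|y-y'|\leq(2X+3)\rho$. Then $m_\rho\in\cM$ and $\|m_\rho\|\lesssim\rho^s$. Every other line satisfies $|\ell(\tau)+2\tau Jx|\geq\rho$ for $x\in\spt\lambda$. Those lines therefore contribute $\lesssim\delta^{-2}(\delta/\rho)^N\leq\delta$ to $M_\delta$. By Jensen's inequality,
\[
M_\delta(x,\tau)^3\lesssim\big(|F_{m_\rho,\delta}|^3*W_\delta\big)(\tau,-2\tau Jx)+\delta^3.
\]
The ball condition on $\lambda$ gives, uniformly in $b$,
\[
\int W_\delta(b+2\tau Jx)\,d\lambda(x)\lesssim\delta^{-2}(\delta/\rho)^{s'}.
\]
Applying Theorem \ref{thm:L3} with $\ve=\eta/2$, and then using $s'<s$, we obtain
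\[
\int\int_{\rho/2<|\tau|\leq\rho}M_\delta^3\,d\tau\,d\lambda\lesssim\delta^{s'-2}\rho^{-s'}\cdot\delta^{2s-3-\eta/2}\rho^s+\delta^3\lesssim\delta^{s'-1-2(2-s)-\eta/2}.
\]
Finally, bound the remaining $k-3$ factors of $M_\delta$ by \eqref{eq:sup} and sum over the $O(\log(2/\delta))$ values of $\rho$. By \eqref{eq:margins}, the total is
\[
\lesssim\log(2/\delta)\,\delta^{s'-1-(k-1)(2-s)-\eta/2}\lesssim\delta^\eta.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:density}
Let $\mu$ be a nonzero admissible measure supported in $B(0,r_0)$. Suppose that $|x|\geq2r_0$ and $\int_{-1}^1V(x,\tau)^kd\tau<\infty$. Then the image of $\mu^k$ under $\Phi_x$ has an $L^2$ density. In particular, $\Delta_x^k(\spt\mu)$ has positive measure.
\end{lem}
\begin{proof}
Let $\ve$ be small, and suppose that $|\Phi_x(y_1,\dots,y_k)-\Phi_x(y_1',\dots,y_k')|\leq\ve$, with all points in $\spt\mu$. The rotation taking the direction of $y_1-x$ to that of $y_1'-x$ has angle at most $\pi/3$. So it equals $r_{\tau_0}$ for some $|\tau_0|\leq\tan(\pi/6)$. By the definition of $\Phi_x$, we have $|(y_j'-x)-r_{\tau_0}(y_j-x)|\leq\ve$ for every $j$. Then \eqref{eq:lines} shows that
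\[
|\ell_{y_j,y_j'}(\tau)-\ell_{x,x}(\tau)|\leq C\ve\qquad\text{for all }j\text{ and all }|\tau-\tau_0|\leq\ve,
\]
where $C$ depends only on $x$. Integrating in $\tau$, we see that the $\mu^k\times\mu^k$ measure of such pairs of tuples is at most
\[
\frac1{\ve}\int_{-1}^1\Big((\mu\times\mu)\{\ell:|\ell(\tau)-\ell_{x,x}(\tau)|\leq C\ve\}\Big)^kd\tau\lesssim\ve^{2k-1}\int_{-1}^1V(x,\tau)^kd\tau.
\]
This is the criterion for an $L^2$ density on $\R^{2k-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $2-\frac1k<s<s_0<\dimH E$. Note that $\frac32<s<2$. Take a Frostman measure of exponent $s_0$ with compact support in $E$. Choose two distinct points $z_1,z_2$ of its support, and let $r_0=\min\{1,|z_1-z_2|/4\}$. Every $x\in\R^2$ is at distance at least $2r_0$ from $z_1$ or from $z_2$.

Fix $i\in\{1,2\}$, and translate so that $z_i=0$. Theorem \ref{thm:admissible} gives a nonzero admissible measure $\mu$ supported in $E\cap B(0,r_0)$. Let $Z_i$ be the Borel set of pins $x$ with $\int_{-1}^1V(x,\tau)^kd\tau=\infty$. We claim that
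\[
\dimH Z_i\leq1+(k-1)(2-s).
\]
The right side is less than $s$. So if the claim failed, $Z_i$ would support a nonzero measure $\lambda$ as in Lemma \ref{lem:restrict}, contradicting that lemma.

By Lemma \ref{lem:density}, $\Delta_x^kE$ has positive measure whenever $x\notin Z_i$ and $|x-z_i|\geq2r_0$. Hence, in the original coordinates, the exceptional set is contained in $Z_1\cup Z_2$. Letting $s$ increase to $\dimH E$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:graphs}]
The squared edge lengths of $(x,y_1,\dots,y_k)$ are polynomials in $\Phi_x(y_1,\dots,y_k)$. By independence and invariance under rigid motions, this polynomial map on $\R^{2k-1}$ is a submersion at some point. It is therefore a submersion off a null set. A submersion takes sets of positive measure to sets of positive measure, and so does the coordinatewise square root on the positive orthant. Apply this to $\Delta_x^kE$.
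\end{proof}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:greedy}]
A sparse set has at most one point in each dyadic $\delta$-cube, so $A$ has a $(\delta,\beta)$-sparse subset $A'$ of largest size. Call a dyadic cube $Q$ of side $r\geq\delta$ \textit{full} if $\#(A'\cap Q)+1>(r/\delta)^\beta$. A full cube contains a point of $A'$, and therefore satisfies $(r/\delta)^\beta\leq2\,\#(A'\cap Q)$. In particular, full cubes have bounded size.

Each point of $A'$ lies in a full cube of side $\delta$. Each point of $A\setminus A'$ lies in a full cube, since otherwise it could be added to $A'$. So the maximal full cubes cover $A$. They are disjoint, and summing the inequality above over them proves the lemma.
\end{proof}

\end{document}
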